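\documentclass[10pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\Si}{\mathfrak{S}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Pl}{\mathrm{Pl}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\St}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{A limit shape for the symmetric group in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Young diagrams of the largest irreducible complex representations of the symmetric
group $\Si_n$ converge to the Logan--Shepp--Vershik--Kerov curve. We prove a limit shape
theorem of this kind in characteristic two. The diagrams of the largest simple
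$\FF_2\Si_n$-modules, and hence those of almost all members of a complete set of primitive
idempotents, converge to a unique curve. This curve is convex and continuously
differentiable, but straight segments make up its full length, so that its slope is a
devil's staircase.

In the first part of the paper we give a positive recursive formula for a family of simple
characters which dominates all simple characters asymptotically. In the second part we study
the resulting energy problem on the binary tree, and read off the curve from its solution.
\end{abstract}

\section{Introduction}

This paper is concerned with the following question. If the unit of a modular group algebra
of $\Si_n$ is written as a sum of primitive orthogonal idempotents, what does a typical
summand look like for large $n$?

\medskip
Over $\mathbb Q$ the answer is classical. One may use the seminormal idempotents, which are
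indexed by standard tableaux, so the number of summands of shape $\mu$ is given by the hook
formula. Logan and Shepp \cite{LS} and Vershik and Kerov \cite{VK1,VK2} turned that formula
into a variational problem. They deduced that the diagrams of the representations of
dimension $\sqrt{n!}\,e^{-o(n)}$, scaled by $1/\sqrt n$, converge to a strictly convex
analytic curve. See \cite{AE} for recent progress on the largest dimension.

\medskip
Over $\FF_p$ the number of summands of shape $\mu$ is the dimension of the simple module
$D^\mu$, which is unknown in general. There are asymptotic formulas and lower bounds, which
are sharp when the first row of $\mu$ contains nearly all the nodes, see \cite{Jam,KMT}.
Rostam \cite{Ro} found the limit shape of the $p$-regularisation of a Plancherel diagram,
a problem in which the weights are the dimensions in characteristic zero. As far as we know,
no limit shape for the modular dimensions has been obtained before.

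\medskip
The Temperley--Lieb quotient of $\FF_p\Si_n$ is much better understood. For odd $p$,
Orme\~no Bast\'ias and Ryom-Hansen \cite{OR} built the $p$-Jones--Wenzl idempotent of
\cite{BLS} by repeatedly passing from $n=(p-1)+pn_2+r$ strands to $n_2$ strands, and
interpreted this as a fractal structure. For $r=0$ their step corresponds to the
{\it Steinberg block} of $GL_2$. Our starting point is the same step for $GL_{2m}$ and $p=2$,
where it reads $n=m(2m-1)+2n_2$. We let $m$ grow like $\sqrt n$. The recursion still reaches
only some of the simple modules, but it turns out to reach enough of them to answer our
question.

\medskip
Let $b(n)$ be the largest dimension of a simple $\FF_2\Si_n$-module. Our main result is the
final Theorem \ref{final}. It provides a convex function $\omega$, supported on an interval
$[0,l]$, such that for $2$-regular partitions $\mu$ of $n\to\infty$
\begin{equation}
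\dim D^{\mu}\ge b(n)\,e^{-o(n)}\quad\Longrightarrow\quad
\int_0^\infty\Bigl|\frac{\mu_{\lceil x\sqrt n\rceil}}{\sqrt n}-\omega(x)\Bigr|\,dx
\longrightarrow 0 .
\end{equation}
The curve is quite unlike its classical counterpart. The function
\begin{equation}
x\longmapsto \frac1{1+|\omega'(x)|}
\end{equation}
increases continuously from $0$ to $1/2$, and yet it is locally constant, with dyadic
rational values, on an open subset of $(0,l)$ of full measure. The proof also identifies the
constant $\kappa$ in $b(n)=\sqrt{n!}\,\kappa^{n/2+o(n)}$ as twice the maximum of an explicit
energy functional.

\medskip
The key ingredient is Theorem \ref{formula}, which takes the place of the hook formula. It
writes the value of a simple character in a Steinberg block as a positive sum of values of a
smaller simple character, with squared Vandermonde determinants as weights. Combined with
Steinberg's tensor product theorem, it leads to a logarithmic energy problem for a family of
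measures indexed by the binary tree. Each measure has an upper constraint, as in the work of
Rakhmanov \cite{Ra} and Dragnev and Saff \cite{DS}, but here the constraint depends on the
measures higher up in the tree, and the masses are free. We show in Theorem \ref{unique} that
there is nevertheless only one maximizer.

\medskip
Our results are restricted to $p=2$. This is used in Lemma \ref{sort}, which moves an
arbitrary restricted weight into a Steinberg block by removing $O(\sqrt n)$ nodes. We do not
have closed formulas for $\kappa$ or for the lengths of the segments of $\omega$.

\medskip
The paper is organized as follows. Section \ref{basic} fixes notation and collects what we
need about simple characters. Section \ref{positive} contains the character formula. In
section \ref{energy} we study the energy problem, and in section \ref{asymptotics} we show
that it governs the simple characters. In section \ref{shape} we determine the structure of
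the curve and prove the main result.

\section{Basic notions}\label{basic}

We write $\lambda'$ for the conjugate of a partition $\lambda$, $|\lambda|$ for its size and
$\unlhd$ for the dominance order. The simple $\FF_2\Si_n$-modules $D^\mu$ are absolutely
simple. They are indexed by the {\it $2$-regular} partitions $\mu$ of $n$, that is those
with distinct parts. We call $\lambda$ {\it restricted} if $\lambda'$ is $2$-regular. Every
partition is uniquely of the form $\lambda=\lambda^\circ+2\nu$ with $\lambda^\circ$
restricted and $\nu$ a partition. We call $\lambda^\circ$ its {\it restricted part}. It has
the same $2$-core as $\lambda$.

\medskip
Let $s_\lambda$ be the Schur function. Let $\ell_\lambda$ be the symmetric function whose
specialization to $K$ variables is the character of the simple
$GL_K(\overline\FF_2)$-module $L(\lambda)$, or zero if $\lambda$ has more than $K$ rows. An
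{\it alphabet} $Y$ is a finite multiset of positive numbers, called letters; zeros may be
added or discarded freely. We write $Y^2$ for the alphabet of squares and $p_k(Y)$ for the
power sums. We use the following standard facts, see \cite{Gr} and \cite{Jan}.

\begin{enumerate}
\item[\bf a)] We have $s_\lambda=\sum_{\nu\unlhd\lambda}d_{\lambda\nu}\ell_\nu$ with
nonnegative integers $d_{\lambda\nu}$ and $d_{\lambda\lambda}=1$. If $d_{\lambda\nu}\ne0$
then $\lambda$ and $\nu$ have the same $2$-core. The $\ell_\lambda$ have nonnegative
coefficients, and their products are sums of $\ell_\nu$'s.
\item[\bf b)] For $|\lambda|=n$, the coefficient of $x_1\cdots x_n$ in $\ell_\lambda$ is
$\dim D^{\lambda'}$ if $\lambda$ is restricted, and zero otherwise.
\item[\bf c)] (Steinberg.) We have
$\ell_{\lambda^\circ+2\nu}(Y)=\ell_{\lambda^\circ}(Y)\,\ell_\nu(Y^2)$.
\item[\bf d)] Let $\gamma^+$ consist of the first $k$ rows of $\gamma$, and $\gamma^-$ of the
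others. If $R$ has $k$ letters, all larger than those of $Y$, then
\begin{equation}\label{parabolic}
\ell_\gamma(R\cup Y)\le \ell_{\gamma^+}(R)\,\ell_{\gamma^-}(Y)
\prod_{q\in R,\ t\in Y}(1-t/q)^{-1}.
\end{equation}
Indeed, $L(\gamma)$ is generated by the module $L(\gamma^+)\boxtimes L(\gamma^-)$ for the
Levi subgroup under the distribution algebra of the opposite unipotent radical, see
\cite[II.2.11]{Jan}.
\end{enumerate}

Suppose that all letters of $Y$ are at most $1$, and let $0<\epsilon\le1/2$. Cauchy's identity
gives $\sum_\lambda s_\lambda(\epsilon Y)^2\le\exp(2\epsilon^2p_1(Y)^2)$, and so
\begin{equation}\label{crude}
\ell_\lambda(Y)\le s_\lambda(Y)\le\epsilon^{-|\lambda|}\exp\bigl(\epsilon^2p_1(Y)^2\bigr).
\end{equation}
In particular $s_\lambda(Y)\le e^{o(N^2)}$ whenever $p_1(Y)=O(N)$ and $|\lambda|=o(N^2)$.

\begin{definition}
Let $m\ge0$ and $\delta=(2m-1,\ldots,1,0)$. For a partition $\gamma$ with $\gamma_1\le 2m$ we
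set $\St m\gamma:=(\delta+2\gamma')'$.
\end{definition}

This is a restricted partition of $m(2m-1)+2|\gamma|$, with at most $2m$ columns. For example,
$\St1{(2)}=(2,2,1)$ and $\St2\emptyset=(3,2,1)$. We need the identity
\begin{equation}\label{block}
s_{\St m\alpha}=\sum_\gamma d_{\alpha\gamma}\,\ell_{\St m\gamma},
\end{equation}
which goes back to Donkin \cite{Do} and Erdmann \cite{Er}. To recall the reason, if
$\lambda$ and $\nu$ have at most $2m$ columns, then by \cite{Do} the number $d_{\lambda\nu}$
is the multiplicity of $\nabla(\lambda')$ in the tilting $GL_{2m}$-module $T(\nu')$. Twisting
by Frobenius and tensoring with $L(\delta)$ is an equivalence onto a sum of blocks. It sends
$\nabla(\alpha')$ to $\nabla(\delta+2\alpha')$ and $T(\gamma')$ to $T(\delta+2\gamma')$, see
\cite[II.3.19, II.10.5, II.E.9]{Jan}. This gives \eqref{block}.

\medskip
The next Lemma says that every restricted weight is close to one of these.

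\begin{lemma}\label{sort}
Let $\lambda$ be restricted and let $m=\lceil\lambda_1/2\rceil$. There are $\gamma$ and
$0\le k\le\lambda_1$ with $|\lambda|=|\St m\gamma|+k$ such that
\[
\ell_\lambda(Y)\le s_{(k)}(Y)\,\ell_{\St m\gamma}(Y)\quad\text{for all }Y.
\]
Moreover, for every $i$ the sums of the first $i$ rows of $\lambda$ and of $\St m\gamma$
differ by at most $k$.
\end{lemma}
\begin{proof}
Lower each nonzero part $\lambda'_i$ by $0$ or $1$ so that it becomes congruent to $2m-i$
modulo $2$. As the parts are distinct, the result has the form $\delta+2\alpha'$. Thus
$\lambda/\St m\alpha$ is a horizontal strip, say of size $k$. By Pieri's rule $\ell_\lambda$
occurs in $s_{(k)}s_{\St m\alpha}$. By \eqref{block} it occurs in
$s_{(k)}\ell_{\St m\gamma}$ for some $\St m\gamma\unlhd\St m\alpha$, which gives the
inequality. Comparing highest weights we get $\lambda\unlhd\St m\gamma+(k)$. Together with
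$\St m\gamma\unlhd\St m\alpha\subseteq\lambda$, this gives the last statement.
\end{proof}

\section{A positive character formula}\label{positive}

Let $Y$ be an alphabet with $K$ positive letters. We set
\[
E(z)=\prod_{x\in Y}(1+xz)=E_0(z^2)+zE_1(z^2),\qquad \Theta(s)=\sum_{x\in Y}\arctan(xs).
\]
Then $E_0(-s^2)=|E(is)|\cos\Theta(s)$ and $sE_1(-s^2)=|E(is)|\sin\Theta(s)$. For
$1\le a\le K/2$ let $\zeta_a>0$ be the solution of $\Theta(\zeta_a)=(a-\frac12)\pi$, and put
$t_a=\zeta_a^{-2}$. We let $T(Y)$ be the set of these numbers, together with $0$ if $K$ is
odd, and call its elements the {\it roots} of $Y$. Counting degrees and taking residues, as in
the classical Hermite--Biehler theorem, we find
\begin{equation}\label{fractions}
E_0(X)=\prod_{t\in T(Y)}(1+tX),\qquad
\frac{E_1(X)}{E_0(X)}=\sum_{t\in T(Y)}\frac{c_t}{1+tX},
\end{equation}
where $c_{t_a}=2t_a/\Theta'(\zeta_a)$, and $c_0>0$ if $K$ is odd. Setting $X=0$ in
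\eqref{fractions} and using $0<\Theta'\le p_1=p_1(Y)$, we get
\begin{equation}\label{spacing}
\sum_t c_t=p_1,\qquad c_t\ge 2t/p_1,\qquad \zeta_{a+1}-\zeta_a\ge\pi/p_1,\qquad
t_a\le (p_1/a)^2 .
\end{equation}
For a finite set $S$ of real numbers we write $\Delta(S)=\prod_{s<t}(t-s)$, the product taken
over pairs in $S$.

\begin{theorem}\label{formula}
For $\gamma_1\le2m$ we have
\begin{equation}\label{main}
\ell_{\St m\gamma}(Y)=\sum_{S\subseteq T(Y),\ |S|=m}\Bigl(\prod_{t\in S}c_t\Bigr)
\Delta(S)^2\,\ell_\gamma\bigl(T(Y)\setminus S\bigr).
\end{equation}
\end{theorem}
\begin{proof}
By \eqref{block} and unitriangularity, it is enough to prove \eqref{main} with Schur functions
on both sides. The calculation is of a type familiar from random matrix theory, compare
\cite{BDS}. Take variables $z_1,\ldots,z_{2m}$, put $X_i=z_i^2$, and let $a(z)$ be the
Vandermonde determinant. The dual Cauchy identity reads
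\[
\det\bigl(z_i^{2m-j}E(z_i)\bigr)=a(z)\prod_iE(z_i)
=\sum_\mu\det\bigl(z_i^{(\mu+\delta)_j}\bigr)s_{\mu'}(Y).
\]
We keep the terms that are even in every $z_i$. On the right we obtain
$a(X)\sum_\alpha s_{\alpha'}(X)s_{\St m\alpha}(Y)$. On the left we obtain, up to sign, the
determinant with columns $X^jE_0(X)$ and $X^{j+1}E_1(X)$ for $0\le j<m$.

We evaluate this determinant by means of \eqref{fractions}. It is a polynomial in the $t$'s and
$c_t$'s, so we may assume that no $t$ is zero. Take the factor $E_0(X_i)$ out of the $i$'th
row. Modulo the columns $1,\ldots,X^{m-1}$, we may replace $X^{j+1}/(1+tX)$ by
$(-t)^{-j-1}/(1+tX)$. The Cauchy--Binet formula then gives
\[
\pm\prod_iE_0(X_i)\sum_{|S|=m}\Bigl(\prod_{t\in S}c_tt^{-m}\Bigr)\Delta(S)\,D_S,
\]
where $D_S$ is the determinant with columns $1,\ldots,X^{m-1}$ and $1/(1+tX)$ for $t\in S$, in
increasing order. This is a Cauchy--Vandermonde determinant, equal to
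\[
D_S=\pm\, a(X)\,\Delta(S)\prod_{t\in S}\Bigl(t^m\prod_i(1+tX_i)^{-1}\Bigr).
\]
The signs do not depend on $S$. We conclude that
\[
\sum_\alpha s_{\alpha'}(X)s_{\St m\alpha}(Y)=\pm\sum_{|S|=m}\Bigl(\prod_{t\in S}c_t\Bigr)
\Delta(S)^2\prod_{t\notin S}\prod_i(1+tX_i).
\]
Setting $X=0$ shows that the sign is $+$. A second use of the dual Cauchy identity finishes the
proof.
\end{proof}

For example, for $Y=\{1,1,1,1\}$ the roots are $3\pm2\sqrt2$, with $c_t=2\pm\sqrt2$. Since
$\ell_{(2)}=p_2$, the formula gives the following dimensions for $GL_4$:
\begin{align*}
\dim L(3,2,1)&=2\,(4\sqrt2)^2=64,\\
\dim L(2,2,1)&=(2+\sqrt2)(3-2\sqrt2)^2+(2-\sqrt2)(3+2\sqrt2)^2=20.
\end{align*}

When iterating \eqref{main} we want all letters to remain at most $1$. The next Lemma allows
this. Its factor $2^{-k(k-1)/2}$ will be important for the limit shape.

\begin{lemma}\label{cut}
Suppose that all letters of $Y$ are at most $1$ and that $\ell_{\St m\gamma}(Y)>0$. Then there
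is a set $S\subseteq T(Y)$ containing all roots larger than $1$, of cardinality $m+k$ with
$0\le k\le p_1(Y)$, such that
\[
\ell_{\St m\gamma}(Y)\le p_1(Y)^m\,9^k\,(k!)^2\,2^{-k(k-1)/2}\,
\Delta(S)^2\,\ell_{\gamma^-}\bigl(T(Y)\setminus S\bigr),
\]
where $\gamma^-$ is $\gamma$ with its first $k$ rows removed.
\end{lemma}
\begin{proof}
Write $T=T(Y)$. By \eqref{main} and \eqref{spacing}, some $S_0$ of cardinality $m$ satisfies
\[
\ell_{\St m\gamma}(Y)\le p_1(Y)^m\Delta(S_0)^2\ell_\gamma(T\setminus S_0).
\]
Let $R$ be the set of roots larger than $1$ outside $S_0$, and put $k=|R|$ and $S=S_0\cup R$.
Then $k\le p_1(Y)$ by \eqref{spacing}. Let $P\le1$ be the product of the numbers $1-t/q$ for
$q\in R$ and $t\in T\setminus S$.

Let $q=\zeta^{-2}\in R$. Since $x\zeta\le1$ for all $x\in Y$, we have
$\zeta\Theta'(\zeta)\ge\Theta(\zeta)/2\ge\pi/4$. Differentiating $E_0(-s^2)$ at $s=\zeta$ we get
\[
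\prod_{t\in T,\ t\ne q}|1-t/q|=\tfrac12\,\zeta\,\Theta'(\zeta)\,|E(i\zeta)|>\tfrac13 .
\]
We multiply these inequalities over $q\in R$. The factors with $t\in R$ contribute
$\Delta(R)\Delta(R^{-1})$, and so
\begin{equation}\label{cutA}
\Delta(S_0)\prod_{q\in R}q^m\le3^kP\,\Delta(R^{-1})\,\Delta(S).
\end{equation}
On the other hand, let $\beta$ be the complement of $\gamma^+$ in the rectangle $((2m)^k)$. Then
$s_{\gamma^+}(R)=s_\beta(R^{-1})\prod q^{2m}$, and Weyl's formula gives
$s_\beta(R^{-1})\le k!/\Delta(R^{-1})$. Hence \eqref{parabolic} implies
\begin{equation}\label{cutB}
\ell_\gamma(T\setminus S_0)\le\frac{k!}{P\,\Delta(R^{-1})}\,
\ell_{\gamma^-}(T\setminus S)\prod_{q\in R}q^{2m}.
\end{equation}
Finally $\Delta(R^{-1})\le k!\,2^{-k(k-1)/2}$, as one sees by expanding the Vandermonde
determinant of the numbers $q^{-1}-\frac12$. The Lemma follows from this, \eqref{cutB} and the
square of \eqref{cutA}.
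\end{proof}

\section{The energy problem}\label{energy}

We now pass to the continuous version of these constructions. A {\it continuous alphabet} $y$
consists of a number $\theta\ge0$ and a positive measure on $(0,1]$ with finite first moment,
also denoted $y$. We set $p_1(y)=\theta+\int x\,dy$, and $p_k(y)=\int x^kdy$ for $k\ge2$. We
let $y^2$ be the image of the measure under $x\mapsto x^2$, with $\theta=0$. Convergence of
continuous alphabets means weak convergence of the measures $\theta\delta_0+x\,dy$ on $[0,1]$.

The {\it Plancherel alphabet} $\Pl_\theta$ has $\theta>0$ and zero measure. We say that $y$ is
{\it admissible} if it is a Plancherel alphabet, or else has $\theta=0$, infinite mass and
support in $(0,b]$ for some $b<1$.

\medskip
The role of $T(Y)$ is played by the measure $By$ on $(0,\infty)$ which in the coordinate
$\tau=\sqrt t$ is
\begin{equation}\label{defB}
By=\frac1\pi\Bigl(\frac\theta{\tau^2}+\int\frac{x}{x^2+\tau^2}\,dy(x)\Bigr)d\tau .
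\end{equation}
Its density lies between $p_1(y)/\pi(1+\tau^2)$ and $p_1(y)/\pi\tau^2$. The measure
$B\delta_\eta$ has mass $1/2$, and Poisson's formula for the half plane gives, for $x>0$,
\begin{equation}\label{poisson}
\int\log|x-t|\,dB\delta_\eta(t)=\tfrac12\log(x+\eta^2),\qquad
\int\log(x^2+t)\,dB\delta_\eta(t)=\log(x+\eta).
\end{equation}
As a limiting case, $\int\log|1-t/x|\,dB\Pl_\theta(t)=0$. We write
$I(\sigma)=\iint\log|s-t|\,d\sigma\,d\sigma$ and call this the energy of $\sigma$, although
the opposite sign is more usual.

\medskip
The vertices of the binary tree are the finite words $v$ in $0$ and $1$. We write $|v|$ for the
length of $v$.

\begin{definition}\label{config}
Let $y$ be admissible and let $1\le d\le\infty$. A configuration of depth $d$ for $y$ is a
family of finite positive measures $\sigma_v$ on $(0,\infty)$, for $|v|<d$, such that the
recursion
\[
y_\emptyset=y,\qquad y_{v0}=y_v^2,\qquad y_{v1}=By_v-\sigma_v
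\]
makes every $y_{v1}$ a positive measure on $(0,1]$. We regard $y_{v1}$ as a continuous alphabet
with $\theta=0$. We write $m_v$ for the mass of $\sigma_v$. The energy of the configuration is
$\sum_{|v|<d}I(\sigma_v)$, and $\En(y)$ is the supremum of the energies in infinite depth.
\end{definition}

Let us record two estimates. From \eqref{defB} we get
\begin{equation}\label{moments}
p_k(y_{v1})\le\frac{p_1(y_v)}{\pi(2k-1)} .
\end{equation}
It follows that $\sum_{j\ge0}2^{j+1}p_1(y_{v10^j})^2\le\frac12p_1(y_v)^2$. Grouping the words
by their number of $1$'s, we obtain
\begin{equation}\label{summable}
\sum_v2^{|v|}p_1(y_v)^2\le C(y):=2\sum_{j\ge0}2^jp_{2^j}(y)^2<\infty .
\end{equation}
Next, let $\rho$ be the arcsine distribution on $[0,1]$. Its potential
$\int\log|t-x|\,d\rho(x)$ equals $-\log4$ on $[0,1]$, and
$-\log4+2\operatorname{arcosh}\sqrt t$ for $t>1$. As $\sigma_v\le By_v$ and
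$\int_1^\infty\tau^{-2}\operatorname{arcosh}\tau\,d\tau=\pi/2$, we have
\begin{equation}\label{arcsine}
\iint\log|t-x|\,d\rho(x)\,d\sigma_v(t)\le p_1(y_v)-m_v\log4 .
\end{equation}
Signed measures of total mass zero have $I\le0$, see \cite[Lemma I.1.8]{ST}. Applying this to
truncations of $\sigma_v$ minus multiples of $\rho$, we get
\begin{equation}\label{coercive}
I(\sigma_v)\le2m_vp_1(y_v)-m_v^2\log4\le p_1(y_v)^2 .
\end{equation}
So the energy is well defined in $[-\infty,\infty)$, and the words of length at least $e$
contribute at most $2^{-e}C(y)$ to it.

\begin{lemma}\label{exists}
In every depth the energy attains a finite maximum. Any sequence of maximizers of depths
$d\to\infty$ has a subsequence that converges, at each vertex, to a maximizer of infinite depth.
\end{lemma}
\begin{proof}
Taking for $\sigma_v$ the restriction of $By_v$ to $(1,\infty)$ gives a configuration with
$I(\sigma_v)=O(p_1(y_v)^2)$. So the suprema are bounded below, uniformly in $d$.

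Consider a sequence of configurations with energies bounded below. By \eqref{summable} and
\eqref{coercive} each $I(\sigma_v)$ is bounded below and each $m_v$ is bounded. The upper bound
on the density of $By_v$ gives tightness and uniform integrability of $\log t$ at infinity.
Along a subsequence, all $\sigma_v$ therefore converge weakly on $[0,\infty)$, and $I$ is upper
semicontinuous. In particular no limit has an atom at $0$. The same density bound shows that the
first moment of $y_{v1}$ on $(0,\epsilon)$ is $O(\sqrt\epsilon)$, so by induction the $y_v$
converge and the limit is a configuration. By the uniform bound on the contribution of long
words, its energy is at least the upper limit of the energies. Both statements follow, the second
because any configuration of infinite depth can be truncated.
\end{proof}

The form $I$ is not negative on measures of arbitrary mass and support, so uniqueness requires
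an argument. We shall find a quadratic form that makes the sum over the tree telescope.

Let $\xi$ be a finite signed measure on $(0,1)$ whose total variation has finite energy. Put
$n_\xi(x)=\xi((x,1))$ and define, with all integrals over $(0,1)$,
\begin{gather*}
H(\xi)=-\iint\log(1-st)\,d\xi\,d\xi=\iint\frac{n_\xi(x)n_\xi(x')}{(1-xx')^2}\,dx\,dx',\\
M(\xi)=\int\frac{n_\xi^2}{1-x}\,dx,\qquad K(\xi)=\int\frac{n_\xi^2}{1+x}\,dx,\qquad
V(\xi)=\int n_\xi^2\,dx-\Bigl(\int n_\xi\,dx\Bigr)^2 .
\end{gather*}
Expanding the logarithm shows $H\ge0$, and the Cauchy--Schwarz inequality shows $H\le M$. A
change of variables gives $M(\xi)-M(\xi^2)=K(\xi)$. We set
\[
P(\xi)=\tfrac12H(\xi)+\tfrac12M(\xi^2)+\tfrac18V(\xi)\ge0 .
\]
Finally, let $B^\circ$ be the linear operator for which $B^\circ\delta_\eta$ is the measure
\[
\frac1\pi\Bigl(\frac\eta{\eta^2+\tau^2}-\frac\eta{1+\eta^2\tau^2}\Bigr)d\tau,\qquad0<\tau<1 .
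\]
This is the part of $B\delta_\eta$ on $(0,1)$ minus the image of the remaining part under
$t\mapsto1/t$.

\begin{lemma}\label{telescope}
Let $y$ and $u$ be signed measures as above, and let $\xi=B^\circ y-u$. Then
\[
I(By-u)+P(u)+P(y^2)\le P(y)-\int_0^1\xi((0,x])^2\,\frac{dx}x .
\]
\end{lemma}
\begin{proof}
For $0<s<t<1$ we have
\[
-\log(t-s)=\int_t^1\frac{dx}x+\int_0^s\frac{dx}{1-x}+\int_0^s\!\!\int_t^1\frac{dx'\,dx}{(x'-x)^2}.
\]
Integrate the three nonnegative kernels on the right against $\xi\otimes\xi$. The second gives
$M(\xi)$, which is therefore finite. The third gives the integral of
$(n_\xi(x)-n_\xi(x'))^2/(x-x')^2$ over $x<x'$. Hence
\begin{equation}\label{hardy}
I(\xi)+M(\xi)\le-\int_0^1\xi((0,x])^2\,\frac{dx}x .
\end{equation}

The kernel $g(s,t)=\log|(1-st)/(s-t)|$ of the form $-I-H$ changes sign under $t\mapsto1/t$. So its
integrals against $B^\circ\delta_\eta$ and $B\delta_\eta$ agree, and \eqref{poisson} gives
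\[
\int g(s,t)\,dB^\circ\delta_\eta(t)=\frac12\log\frac{1+s\eta^2}{s+\eta^2},\qquad
\iint g\,dB^\circ\delta_\eta\,dB^\circ\delta_{\eta'}=\frac12\log\frac{1+\eta\eta'}{\eta+\eta'} .
\]
Write $z=y^2$. Again by \eqref{poisson},
\[
I(By-u)=\tfrac12\iint\log(s+t)\,dy\,dy-\iint\log(s+t)\,du\,dz+I(u).
\]
Comparing these formulas we arrive at
\begin{equation}\label{green}
I(By-u)=I(\xi)+H(\xi)+\tfrac12\bigl(H(y)-H(z)\bigr)-H(u)-J,
\end{equation}
where $J=\iint\log(1+st)\,du\,dz=\iint n_u(x)n_z(x')(1+xx')^{-2}dx\,dx'$. For this term we use
\begin{equation}\label{cross}
K(u)+K(z)+2J=\iint\frac{(n_u(x)+n_z(x'))^2}{(1+xx')^2}\,dx\,dx'\ge\tfrac14\bigl(V(u)+V(z)\bigr).
\end{equation}

We next bound $M(B^\circ y)$. We have $n_{B^\circ y}(\tau^2)=\int_0^1k_\tau(\eta)n_y(\eta)\,d\eta$,
where
\[
\pi k_\tau(\eta)=\frac{\partial}{\partial\eta}
\Bigl(\arctan\frac\eta\tau+\arctan\eta\tau-2\arctan\eta\Bigr)
=\frac\tau{\tau^2+\eta^2}+\frac{\tau^{-1}}{\tau^{-2}+\eta^2}-\frac2{1+\eta^2}.
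\]
The expression in brackets vanishes at $\eta=0$ and $\eta=1$, so $k_\tau$ has mean zero on $(0,1)$.
From
\[
\int_0^\infty\frac{ab\,d\eta}{(a^2+\eta^2)(b^2+\eta^2)}=\frac\pi{2(a+b)}
\qquad\text{we get}\qquad
\int_0^\infty k_\tau^2\,d\eta=\frac{(1-\tau)^4}{4\pi\tau(1+\tau^2)} .
\]
The Cauchy--Schwarz inequality now gives
\begin{equation}\label{smooth}
M(B^\circ y)\le V(y)\int_0^1\frac{(1-\tau)^4}{4\pi\tau}\,\frac{2\tau\,d\tau}{1-\tau^2}
\le\frac{V(y)}{8\pi}.
\end{equation}

By \eqref{green}, \eqref{cross} and the relation between $M$ and $K$,
\[
I(By-u)+P(u)+P(z)-P(y)\le I(\xi)+H(\xi)+\tfrac12(M-H)(u)-\tfrac18V(y).
\]
The quadratic form $M-H$ is nonnegative, so $\frac12(M-H)(u)\le(M-H)(\xi)+M(B^\circ y)$. The Lemma
now follows from \eqref{smooth} and \eqref{hardy}.
\end{proof}

\begin{theorem}\label{unique}
For admissible $y$ there is exactly one maximizer of infinite depth.
\end{theorem}
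\begin{proof}
Suppose that there are two. Let $\dot\sigma_v$ and $\dot y_v$ denote the differences of their
measures. Then $\dot y_\emptyset=0$, $\dot y_{v0}=\dot y_v^2$ and
$\dot y_{v1}=B\dot y_v-\dot\sigma_v$. By induction, using \eqref{poisson}, each $\dot y_v$ is a
finite signed measure on $(0,1)$ whose total variation has finite energy.

Apply Lemma \ref{telescope} to $\dot y_v$ and $\dot y_{v1}$, and sum over $|v|<d$. As $P\ge0$ and
$P(\dot y_\emptyset)=0$, we get
\[
\sum_{|v|<d}I(\dot\sigma_v)\le-\sum_{|v|<d}\int_0^1\xi_v((0,x])^2\,\frac{dx}x,\qquad
\xi_v=B^\circ\dot y_v-\dot y_{v1}.
\]
For a shortest $v$ with $\dot\sigma_v\ne0$ we have $\xi_v=\dot\sigma_v\neq0$. So for large $d$ the left
hand side stays below a negative constant. But the average of the two maximizers is a
configuration, and its energy is $\En(y)-\frac14\sum_vI(\dot\sigma_v)$. This is a contradiction.
\end{proof}

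Definition \ref{config} ignores the condition $\gamma_1\le2m$ of Theorem \ref{formula}. We now show
that the maximizer satisfies its continuous version automatically. Set
\[
h_v=\sum_{j\ge0}2^{j+1}m_{v0^j},\qquad b_0=e^{-1/48}.
\]

\begin{theorem}\label{estimates}
For the maximizer of infinite depth, and for every $v$, we have
\[
m_v\le\tfrac34\,p_1(y_v),\qquad 2m_v-h_{v1}\ge\tfrac1{32}\,p_1(y_v),\qquad
\supp y_{v1}\subseteq(0,b_0].
\]
\end{theorem}
\begin{proof}
These statements pass to limits, by Fatou's lemma in the case of $h_{v1}$. So by Lemma \ref{exists}
and Theorem \ref{unique} we may consider a maximizer of finite depth $d$, with $m_w=0$ for
$|w|\ge d$. Define
\[
U_w(x)=\int\log|x-t|\,d\sigma_w(t),\qquad
\Psi_w(x)=\sum_{j<d-|w|}U_{w0^j}\bigl(-x^{2^{j+1}}\bigr),\qquad W_w=2U_w-\Psi_{w1}.
\]
These functions are continuous on $(0,\infty)$, since $\sigma_w$ has a locally bounded density.
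Supports are taken in $(0,\infty)$. We prove by downward induction on $|v|$ that the Theorem holds
and that
\begin{equation}\label{EL}
U_v\ge0\ \text{ on }(0,\infty),\qquad W_v=0\ \text{ on }\supp y_{v1}.
\end{equation}
If $y_v=0$ there is nothing to prove. Otherwise $u:=y_{v1}$ has infinite mass, as do all
$y_{v1w}$.

\medskip
We first vary $\sigma_v$. Let $G$ be a Borel set with compact closure in $(0,1]$. We add
$\epsilon u|_G$ to $\sigma_v$, or subtract $\epsilon\sigma_v|_G$ from it. At the other vertices we
keep the densities $d\sigma_w/dBy_w\in[0,1]$ fixed. This gives a configuration depending linearly on
$\epsilon$. By the lower bound on the density \eqref{defB}, each $\sigma_w$ with $w\neq v$ changes by
at most $O(\epsilon)\sigma_w$. So the energy is a quadratic polynomial in $\epsilon$.

For $w$ beginning with $v1$, we claim that a change $\dot y$ of $y_w$ changes the energy of the
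subtree at $w$ by $\int\Psi_w\,d\dot y$, to first order. Indeed, $B\dot y$ is shared between $\sigma_w$
and $y_{w1}$. The first share is integrated against $2U_w$ and the second, inductively, against
$\Psi_{w1}$. By \eqref{EL} for $w$ and \eqref{poisson}, the two shares together give
$\int2U_w\,dB\dot y=\int U_w(-x^2)\,d\dot y$. The subtree at $w0$ adds $\int\Psi_{w0}(x^2)\,d\dot y$,
and the claim follows. Maximality therefore implies
\begin{equation}\label{signs}
W_v\le0\ \text{ on }\supp u,\qquad W_v\ge0\ \text{ on }(0,1)\cap\supp\sigma_v .
\end{equation}

Let $b=\max\supp u$, $g=2m_v-h_{v1}$ and $e=d-|v|-1$. For $x\ge b$ and $X>0$ we get from
\eqref{poisson}
\begin{align*}
2U_v(x)&=2m_v\log x+\int\log(1+t/x)\,dy_{v0}-2\int\log(1-t/x)\,du,\\
U_w(-X^2)&=2m_w\log X+\int\log(1+t/X)\,dy_w-\int\log(1+t/X^2)\,dy_{w1}\qquad(w=v10^j).
\end{align*}
Since $\prod_{j<e}(1+q^{2^j})=(1-q^{2^e})/(1-q)$, it follows that $W_v(x)=g\log x+Q(x)$ for $x\ge b$,
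where
\begin{multline*}
Q(x)=\int\log(1+t/x)\,dy_{v0}-\int\log(1-t/x)\,du\\
-\int\log\bigl(1-(t/x)^{2^e}\bigr)\,du+\sum_{j<e}\int\log\bigl(1+t/x^{2^{j+1}}\bigr)\,dy_{v10^j1}.
\end{multline*}
All four terms are nonnegative and nonincreasing. Put $A=p_1(u)+\frac12p_2(y_v)>0$. The first two
terms show that $Q\ge A$ on $[b,1]$ and that $-xQ'(x)\ge A$ on $(b,1)$.

Thus $W_v(1)>0$, and so $b<1$ by \eqref{signs}. Then $[b,1)\subseteq\supp\sigma_v$, and
\eqref{signs} gives $W_v(b)=0$. In particular $W_v'$ is positive somewhere in $(b,1)$. These two facts
yield
\begin{equation}\label{gA}
g\log(1/b)\ge A,\qquad g\ge A .
\end{equation}

It follows that $W_v>0$ on $[1,\infty)$, and hence $W_v\ge0$ on all of $\supp\sigma_v$. On each
interval complementary to this support, $U_v$ is concave and $\Psi_{v1}$ is convex as a function of
$\log x$. So $W_v$ is concave in $\log x$, and is nonnegative there too. This includes an interval
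$(0,\beta)$, on which $W_v$ is bounded below and hence nonincreasing. So $W_v\ge0$ everywhere, and
$W_v=0$ on $\supp u$. Moreover $\Psi_{v1}\ge0$, because $U_w(-X)\ge U_w(X)\ge0$ by induction. This
proves \eqref{EL}.

\medskip
Now \eqref{arcsine} and $U_v\ge0$ give $m_v\le p_1(y_v)/\log4\le\frac34p_1(y_v)$. Using
$\arctan s\ge s-s^2$, we find
\[
16\,p_1(u)\ge By_v\bigl((\tfrac1{16},\infty)\bigr)-m_v
\ge\frac{4p_1(y_v)-16p_2(y_v)}\pi-\frac34p_1(y_v)\ge\frac12p_1(y_v)-8p_2(y_v).
\]
Hence $A\ge p_1(y_v)/32$. As $g\le\frac32p_1(y_v)$, the remaining two statements follow from
\eqref{gA}.
\end{proof}

From now on $\sigma_v$, $y_v$, $m_v$ and $h_v$ refer to the maximizer of infinite depth. Every
nonzero $y_v$ is admissible, and the subtree at $v$ is the maximizer for $y_v$. For such $v$ we have
$m_v>0$, since $\sigma_v=By_v$ on $(1,\infty)$.

\section{Asymptotics of simple characters}\label{asymptotics}

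We fix an admissible $y$ and attach a curve to each vertex. For a nonincreasing function $f\ge0$ on
$(0,\infty)$, let $f^T$ be the function obtained by reflecting the region under its graph in the
diagonal. If $f\le2m$ we set
\[
\St mf=\bigl((2m-x)_++2f^T\bigr)^T .
\]
Let $\varphi_v^{(d)}=0$ for $|v|=d$, and define $\varphi^{(d)}_v$ for shorter words by the recursion
\begin{equation}\label{recursion}
\varphi_v=\St{m_v}{\varphi_{v1}}+2\varphi_{v0}.
\end{equation}
By induction, using Theorem \ref{estimates} and \eqref{moments}, the function $\varphi_v^{(d)}$ is
convex, bounded by $h_v<\infty$, and zero beyond $5p_1(y_v)$. It increases with $d$. Its limit
$\varphi_v$ is convex and satisfies \eqref{recursion}. It has height $\varphi_v(0+)=h_v$ and support
$[0,r_v]$, where
\begin{equation}\label{width}
r_v\le5\,p_1(y_v).
\end{equation}

Let $N$ be a real parameter tending to infinity. The {\it profile} of a partition $\lambda$ is the
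function $[\lambda](x)=\lambda_{\lceil Nx\rceil}/N$. For alphabets $Y=Y^N$ with letters at most $1$, we
write $Y\to y$ if $N^{-1}\sum_{x\in Y}\delta_x$ converges to $y$ as a continuous alphabet. In that case
$Y^2\to y^2$, and $\Theta(s)/N$ tends to $\pi By((s^{-2},\infty))$. Hence
\begin{equation}\label{roots}
N^{-1}\sum_{t\in T(Y)}\delta_t\longrightarrow By\quad\text{vaguely on }(0,\infty).
\end{equation}
The last inequality of \eqref{spacing} controls the two ends:
\begin{equation}\label{tails}
\sum_{t\in T(Y),\ t<\epsilon}t=O(N\sqrt\epsilon),\qquad
\sum_{t\in T(Y),\ t>1/\epsilon}\log t=O\bigl(N\sqrt\epsilon\log(1/\epsilon)\bigr).
\end{equation}

\begin{theorem}\label{upper}
Let $Y\to y$, and let $\lambda=\lambda^N$ be partitions of size $O(N^2)$. Then
\[
\limsup N^{-2}\log\ell_\lambda(Y)\le\En(y).
\]
Suppose that $\lambda$ is extremal, by which we mean that $N^{-2}\log\ell_\lambda(Y)\to\En(y)$. Then
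\begin{description}
\item[a)] the first row of the restricted part satisfies $\lambda^\circ_1/N\to2m_\emptyset$;
\item[b)] $\liminf\,[\lambda](x)\ge\varphi_\emptyset(x)$ for all $x>0$.
\end{description}
\end{theorem}
\begin{proof}
We may pass to subsequences throughout, and may assume that $N^{-2}\log\ell_\lambda(Y)$ has a limit
$L>-\infty$. We construct pairs $(\lambda_v,Y_v)$ recursively, starting from $(\lambda,Y)$. Write
$\lambda_v=\lambda_v^\circ+2\lambda_{v0}$ and put $Y_{v0}=Y_v^2$. Apply Lemma \ref{sort} to
$\lambda_v^\circ$, and then Lemma \ref{cut}. The latter produces a set $S_v$, an integer $k_v$ and a
partition $\lambda_{v1}:=\gamma^-$. Put $Y_{v1}=T(Y_v)\setminus S_v$.

We have $|\lambda_{v0}|+|\lambda_{v1}|\le|\lambda_v|/2$. For fixed $v$, the numbers $p_1(Y_v)$, $|S_v|$
and the first row of $\lambda_v^\circ$ are $O(N)$. So Steinberg's theorem, the two Lemmas and
\eqref{crude} give
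\begin{equation}\label{step}
\ell_{\lambda_v}(Y_v)\le e^{o(N^2)}\,2^{-k_v^2/2}\,\Delta(S_v)^2\,
\ell_{\lambda_{v0}}(Y_{v0})\,\ell_{\lambda_{v1}}(Y_{v1}).
\end{equation}

By a diagonal argument we may assume, for all $v$, that $k_v/N\to\bar k_v$ and that
$N^{-1}\sum_{t\in S_v}\delta_t$ converges weakly on $[0,\infty)$ to a measure $\bar\sigma_v$. By
\eqref{roots} and \eqref{tails} we then have $Y_v\to\bar y_v$, where the $\bar y_v$ obey the recursion of
Definition \ref{config} on $(0,\infty)$, and hence \eqref{summable}. Truncating the logarithm from below
and using \eqref{tails}, we get $\limsup N^{-2}\log\Delta(S_v)^2\le I(\bar\sigma_v)$.

Now iterate \eqref{step} down to depth $d$, and there use \eqref{crude} with $\epsilon=1/2$. Since
$\sum_{|v|=d}|\lambda_v|\le2^{-d}|\lambda|$, we obtain from \eqref{summable} that
\[
L\le\sum_{|v|<d}\Bigl(I(\bar\sigma_v)-\frac{\log2}2\,\bar k_v^2\Bigr)+O(2^{-d}).
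\]
As $L>-\infty$, no $\bar\sigma_v$ has an atom at $0$. So $(\bar\sigma_v)$ is a configuration, and
$L\le\En(y)$.

If $L=\En(y)$, then all $\bar k_v$ vanish, and $\bar\sigma_v=\sigma_v$ by Theorem \ref{unique}. The first
row of $\lambda_v^\circ$ is $2(|S_v|-k_v)+O(1)$, which proves {\bf a)}. For {\bf b)} we may assume, by
Helly's theorem, that each $[\lambda_v]$ converges almost everywhere. Neither the modification of
Lemma \ref{sort} nor the removal of $o(N)$ rows changes such a limit. So the limits satisfy
\eqref{recursion}. Being nonnegative, they dominate $\varphi_v^{(d)}$ for every $d$, and hence
$\varphi_v$. As profiles are monotone and $\varphi_\emptyset$ is continuous, {\bf b)} follows.
\end{proof}

\begin{theorem}\label{lower}
Let $Y\to y$ and $\eta>0$. There are a function $f$ with $\int|f-\varphi_\emptyset|<\eta$, and partitions
$\lambda=\lambda^N$ of size $N^2\int f+O(N)$, such that $[\lambda]\to f$ in $L^1$ and
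\[
\liminf N^{-2}\log\ell_\lambda(Y)\ge\En(y)-\eta .
\]
If $y$ is a Plancherel alphabet these partitions are restricted. Letting $\eta\to0$ slowly, we obtain an
extremal sequence whose profiles converge to $\varphi_\emptyset$ in $L^1$.
\end{theorem}
\begin{proof}
Fix a large $d$ and then a small $\epsilon$. For $|v|<d$ let $\bar\sigma_v$ be the restriction of
$\sigma_v$ to $[\epsilon,1/\epsilon]$, and let $\bar m_v$ be its mass. By Theorem \ref{estimates} we may
assume that $h_{v1}<2\bar m_v$ whenever $y_v\ne0$.

We construct alphabets $Y_v\to y_v$, starting from $Y_\emptyset=Y$. Put $Y_{v0}=Y_v^2$. Since
$\bar\sigma_v+y_{v1}\le By_v$, we can use \eqref{roots} to choose disjoint subsets
$S_v\subseteq[\epsilon,2/\epsilon]$ and $Y_{v1}\subseteq(0,1]$ of $T(Y_v)$ whose counting measures, divided
by $N$, tend to $\bar\sigma_v$ and $y_{v1}$. One simply divides the roots in short intervals
proportionally. By \eqref{tails} we have $Y_{v1}\to y_{v1}$. Removing $o(N)$ roots, or adding $o(N)$ roots
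from $(1/\epsilon,2/\epsilon)$, we arrange that $|S_v|=\lfloor N\bar m_v\rfloor$.

By \eqref{spacing}, the gaps between elements of $S_v$ and the weights $c_t$ for $t\in S_v$ are at least a
constant times $1/N$. So the logarithmic singularity is uniformly integrable, and
\[
\liminf N^{-2}\log\Bigl(\Delta(S_v)^2\prod_{t\in S_v}c_t\Bigr)\ge I(\bar\sigma_v).
\]

Now let $\lambda_v=\emptyset$ for $|v|=d$, and $\lambda_v=\St{|S_v|}{\lambda_{v1}}+2\lambda_{v0}$ for
$|v|<d$. This is well defined for large $N$, since inductively the first row of $\lambda_w$ is at most
$Nh_w$. Keeping one term of \eqref{main} and discarding unused letters, we get
\[
\ell_{\lambda_v}(Y_v)\ge\Bigl(\prod_{t\in S_v}c_t\Bigr)\Delta(S_v)^2\,
\ell_{\lambda_{v0}}(Y_{v0})\,\ell_{\lambda_{v1}}(Y_{v1}).
\]
Thus $\lambda=\lambda_\emptyset$ satisfies
$\liminf N^{-2}\log\ell_\lambda(Y)\ge\sum_{|v|<d}I(\bar\sigma_v)$. Its size is
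$\sum_v2^{|v|}|S_v|(2|S_v|-1)$. Its profile tends to the function $f$ defined like
$\varphi^{(d)}_\emptyset$, with $\bar m_v$ in place of $m_v$. For large $d$ and small $\epsilon$ this gives
what we want. In the Plancherel case $y_0=0$, so $\lambda_0=\emptyset$ and $\lambda$ is restricted.
\end{proof}

\section{The limit shape}\label{shape}

The graph of $\St{m_v}{\varphi_{v1}}$ begins with a segment of slope $-1$, lying over the interval
$[0,2m_v-h_{v1}]$. Our next goal is to show that the term $2\varphi_{v0}$ of \eqref{recursion} modifies
only this segment. For this we go back to representation theory.

\begin{lemma}\label{separate}
For every $v$ we have $f_v:=2m_v-h_{v1}-r_{v0}\ge0$.
\end{lemma}
\begin{proof}
We may assume that $y_v\ne0$. The function $x+\St{m_v}{\varphi_{v1}}(x)$ is at least $2m_v$, with equality
exactly on $[0,2m_v-h_{v1}]$. Suppose that $f_v<0$. Then $\varphi_{v0}$ is positive on this interval, and so
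\[
\Lambda:=\min_{x\ge0}\bigl(x+\varphi_v(x)\bigr)>2m_v .
\]
Let the minimum be attained at $x_0$. Choose alphabets $Y\to y_v$ and, by Theorem \ref{lower}, an extremal
sequence $\lambda$ with $[\lambda]\to\varphi_v$ in $L^1$. By monotonicity the convergence is also pointwise.

By convexity, $\varphi_v(x)-(\Lambda-x)$ is nonincreasing on $[0,x_0]$, and $\varphi_v^T(x)-(\Lambda-x)$ is
nonincreasing on $[0,\Lambda-x_0]$. We can therefore approximate $\varphi_v$ by starting from a staircase
with first row $\lfloor\Lambda N\rfloor$, adding horizontal dominoes to its first $x_0N$ rows and vertical
dominoes to its first $(\Lambda-x_0)N$ columns. Carry this out with $(1-\epsilon)N$ in place of $N$, where
$\epsilon\to0$ slowly. We obtain partitions $\tilde\lambda\subseteq\lambda$ with
$|\lambda/\tilde\lambda|=o(N^2)$, whose $2$-cores have first row $\Lambda N-o(N)$.

By the Littlewood--Richardson rule, $s_\lambda$ occurs in $s_\beta s_{\tilde\lambda}$ for some $\beta$ of
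size $o(N^2)$. Hence $\ell_\lambda(Y)\le s_\beta(Y)\ell_\nu(Y)$ for some $\nu$ with
$d_{\tilde\lambda\nu}\ne0$. By \eqref{crude} and Theorem \ref{upper}, the sequence $\nu$ is extremal too. But
$\nu^\circ$ has the same $2$-core as $\tilde\lambda$, and so $\nu_1^\circ\ge\Lambda N-o(N)$. This contradicts
{\bf a)} of Theorem \ref{upper}.
\end{proof}

Let $\Gamma_v$ be the graph of $\varphi_v$, from $(0,h_v)$ to $(r_v,0)$. We measure a step of $A$ to the right
and $B$ downwards by its {\it length} $A+B$ and its {\it direction} $\vartheta=B/(A+B)$. Let $\chi_v$ be the
distribution of the direction along $\Gamma_v$. It is a measure on $[0,1]$ of total mass $L_v=h_v+r_v$.

By \eqref{recursion} and Lemma \ref{separate}, the curve $\Gamma_v$ consists of three consecutive pieces. The
first is the image of $\Gamma_{v0}$ under $(A,B)\mapsto(A,A+2B)$. The second is a segment of slope $-1$ and
length $2f_v$. The third is the image of $\Gamma_{v1}$ under $(A,B)\mapsto(2A+B,B)$. Both maps double lengths,
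and so
\begin{equation}\label{selfsimilar}
\chi_v=2\Bigl(\frac{1+\vartheta}2\Bigr)_{\!*}\chi_{v0}+2f_v\,\delta_{1/2}
+2\Bigl(\frac\vartheta2\Bigr)_{\!*}\chi_{v1}.
\end{equation}

\begin{theorem}\label{devil}
Suppose that the word $w$ contains a $1$ and that $y_w\ne0$. Then $\chi_w$ has support $[0,1]$ and is
concentrated on the dyadic rationals.
\end{theorem}
\begin{proof}
All descendants of $w$ satisfy the same hypotheses, and so have positive length. Iterating
\eqref{selfsimilar}, we see that every closed dyadic interval has positive measure. This proves the first
statement.

For the second, we show that a fixed proportion of $\Gamma_w$ is a segment. By Theorem \ref{estimates} the
support of $y_w$ lies in $(0,b_0]$, and so
\[
L_w\le p_1(y_w)\Bigl(5+\tfrac32\sum_{j\ge0}2^jb_0^{2^j-1}\Bigr)=C\,p_1(y_w)
\]
with an absolute constant $C$. Let $j$ be minimal such that $p_2(y_{w0^j})\le p_1(y_{w0^j})/320$. Since
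$b_0^{512}<1/320$ we have $j\le9$. By minimality, $p_1(y_{w0^j})\ge320^{-9}p_1(y_w)$. Theorem
\ref{estimates} and \eqref{width} then give
\[
f_{w0^j}\ge\tfrac1{32}\,p_1(y_{w0^j})-5\,p_2(y_{w0^j})\ge\tfrac1{64}\,p_1(y_{w0^j})\ge c\,L_w
\]
with an absolute constant $c>0$.

Let $\beta\le1$ be the supremum, over all $w$ as in the Theorem, of the proportion of $\chi_w$ carried by the
non-dyadic numbers. Apply \eqref{selfsimilar} at $w,w0,\ldots,w0^j$. This writes $\chi_w$ as a sum of dyadic
atoms, of total mass at least $cL_w$, and of multiples of images of other such measures under maps that
preserve dyadic rationals. Hence $\beta\le(1-c)\beta$, and $\beta=0$.
\end{proof}

We can now prove our final Theorem. Take $y=\Pl_1$ and set
\begin{equation}\label{omega}
\kappa=2\,\En(\Pl_1),\qquad \omega(x)=\kappa^{-1/2}\,\varphi_\emptyset^T(\kappa^{1/2}x),\qquad
l=2\kappa^{-1/2}m_\emptyset .
\end{equation}

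\begin{theorem}\label{final}
Let $b(n)$ be the largest dimension of a simple $\FF_2\Si_n$-module.
\begin{description}
\item[a)] Let $\mu$ run through a sequence of $2$-regular partitions of sizes $n\to\infty$, and suppose that
$\dim D^\mu\ge b(n)e^{-o(n)}$. Then $\mu_{\lceil x\sqrt n\rceil}/\sqrt n\to\omega(x)$ in $L^1(0,\infty)$.
\item[b)] The function $\omega$ is bounded and convex, has support $[0,l]$, and is continuously differentiable
on $(0,l)$. On this interval $1/(1+|\omega'|)$ increases from the limit $0$ to the value $1/2$. It is locally
constant, with dyadic rational values, on an open subset of full measure.
\item[c)] We have $b(n)=\sqrt{n!}\,\kappa^{n/2+o(n)}$, and $e^2/8<\kappa<1$.
\end{description}
\end{theorem}
\begin{proof}
Let $Y$ consist of $K$ letters equal to $N/K$. For $|\lambda|=n$ and $K\to\infty$, the value
$\ell_\lambda(Y)$ tends to $N^n/n!$ times the coefficient of $x_1\cdots x_n$ in $\ell_\lambda$. So we can
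choose $K=K(N)\ge N^2$ such that
\begin{equation}\label{plancherel}
\Bigl|\ell_{\mu'}(Y)-\frac{N^n\dim D^\mu}{n!}\Bigr|\le e^{-N^3}
\end{equation}
for all $2$-regular $\mu$ of size $n\le N^3$. Then $\theta Y\to\Pl_\theta$ for every $\theta>0$.

We first determine the area $a=\int\varphi_\emptyset>0$. Multiplying all measures by $\theta$ shows that
$\En(\Pl_\theta)=\theta^2\kappa/2$. Theorem \ref{lower} gives an extremal sequence $\lambda$ for $Y$ with
$|\lambda|/N^2\to a$. We have $\ell_\lambda(\theta Y)=\theta^{|\lambda|}\ell_\lambda(Y)$, so Theorem
\ref{upper} yields $\kappa/2+a\log\theta\le\theta^2\kappa/2$ for all $\theta>0$. Differentiating at
$\theta=1$ we get $a=\kappa$. In particular $\kappa>0$, so \eqref{omega} makes sense.

Next take $N=\sqrt{n/\kappa}$. Theorem \ref{upper} and \eqref{plancherel} give
$b(n)N^n/n!\le e^{n/2+o(n)}$, which by Stirling's formula is the upper bound for $b(n)$ in {\bf c)}. For the
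lower bound, take $\eta$, $f$ and $\lambda$ as in Theorem \ref{lower}, and put $a_\eta=\int f$. We may choose
$N=\sqrt{n/a_\eta}-O(1)$ such that $n-O(\sqrt n)\le|\lambda|\le n$. By Frobenius reciprocity $b$ is
nondecreasing. Hence
\[
\liminf\frac1n\log\frac{b(n)}{\sqrt{n!}}\ge\frac12\log a_\eta-\frac12+\frac{\kappa/2-\eta}{a_\eta},
\]
and the right hand side tends to $\frac12\log\kappa$ as $\eta\to0$. This proves the formula for $b(n)$.

For $\mu$ as in {\bf a)} and $N=\sqrt{n/\kappa}$, it follows that $\mu'$ is extremal. So
$\liminf\,[\mu']\ge\varphi_\emptyset$ by Theorem \ref{upper}. Both $[\mu']$ and $\varphi_\emptyset$ have
integral $\kappa$, and therefore $[\mu']\to\varphi_\emptyset$ in $L^1$. Transposing and rescaling gives
{\bf a)}.

For {\bf b)}, note that $1/(1+|\omega'|)$ is the direction of $\Gamma_\emptyset$ at the corresponding point.
We have $\chi_0=0$ since $y_0=0$, and $f_\emptyset>0$ by Theorem \ref{estimates}. By \eqref{selfsimilar} and
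Theorem \ref{devil}, the measure $\chi_\emptyset$ has support $[0,1/2]$, has an atom at $1/2$, and is
concentrated on the dyadic rationals. The direction is monotone along the curve. As its distribution has full
support, it has no jumps. As it is dyadic almost everywhere, its dyadic level sets are countably many
intervals whose union has full measure.

It remains to bound $\kappa$. Clearly $\kappa\le1$. If $\kappa=1$, the Specht modules labelled by the
maximizers would have dimension $\sqrt{n!}\,e^{-o(n)}$. Their diagrams would then converge to the strictly
convex curve of \cite{LS,VK1,VK2}, contradicting {\bf a)} and {\bf b)}. On the other hand, staircases are
$2$-cores, so their Specht modules are simple. By the hook formula they have dimension
$\sqrt{n!}\,(e^2/8)^{n/2+o(n)}$. Their diagrams do not converge to $\omega$, and so $\kappa>e^2/8$ by {\bf a)}.
\end{proof}

This answers the question from the introduction.

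\begin{corollary}
For every $\epsilon>0$ there is $c>0$ such that the following holds for large $n$. In any complete set of
primitive orthogonal idempotents of $\FF_2\Si_n$, all but a proportion $e^{-cn}$ belong to partitions whose
rescaled diagram is within $\epsilon$ of $\omega$ in $L^1$.
\end{corollary}
\begin{proof}
Exactly $\dim D^\mu$ of the idempotents belong to $\mu$. By {\bf a)} of Theorem \ref{final} there is $c>0$
such that, for large $n$, we have $\dim D^\mu\le b(n)e^{-2cn}$ whenever the distance exceeds $\epsilon$. There
are only $e^{O(\sqrt n)}$ partitions of $n$.
\end{proof}

Formula \eqref{selfsimilar} shows where the steps of the staircase come from. Each of them belongs to a vertex
of the binary tree, that is to a finite sequence of Frobenius twists and passages to a Steinberg block, and the
binary digits of its direction record this sequence. In this sense the recursion behind the $p$-Jones--Wenzl
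idempotents is visible in the shape of a typical primitive idempotent of the whole group algebra.

\end{document}
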